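\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,enumitem,hyperref}
\usepackage[T1]{fontenc}
\usepackage[centering]{geometry}

\newcommand{\QZ}{\mathrm{QZ}}
\newcommand{\sub}{\mathbf{Sub}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Var}{\operatorname{Var}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}

\title{Kazhdan--Margulis and Wang theorems\\ for lattices in products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a product of at least two non-discrete, topologically simple, totally disconnected locally compact groups with Kazhdan's property (T). We show that the covolumes of the lattices of $G$ with dense projections are bounded away from~$0$, and that up to automorphisms of $G$, only finitely many of these lattices have covolume below a given bound. The lattices may be non-uniform, and $G$ is not assumed to be linear or compactly presented. The result applies to products of complete Kac--Moody groups.

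The lower bound comes from an estimate that does not require property (T). In any product of non-discrete, compactly generated, quasi just-non-compact groups, it controls the thin part of an irreducible lattice in terms of the spectral gap. The finiteness statement also uses a local rigidity theorem, which is of independent interest. Finally, for Kazhdan factors we prove Benjamini--Schramm convergence of irreducible lattices of growing covolume, and we bound the number of generators linearly in the covolume.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Covolume bounds}

Two classical theorems describe the covolumes of lattices in a semisimple Lie group without compact factors. Kazhdan--Margulis \cite{KM} proved that they admit a positive lower bound. H.~C.~Wang \cite{Wang} proved that if no factor is locally isomorphic to $\mathrm{SL}_2(\mathbf R)$ or $\mathrm{SL}_2(\mathbf C)$, then an upper bound on the covolume leaves only finitely many conjugacy classes of lattices. Both statements fail in the automorphism group of a regular tree \cite{BK}.

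Burger--Mozes \cite{BM} and Caprace--Le Boudec \cite{CLB} investigated whether these theorems survive in a product $G=G_1\times\dots\times G_n$ of totally disconnected locally compact (\textbf{tdlc}) groups. Here $n\geq 2$, and one considers lattices $\Gamma$ with \textbf{dense projections}, meaning that the projection $p_i(\Gamma)$ is dense in $G_i$ for every $i$. Analogues of both theorems are obtained in \cite{CLB} for the lattices that are \textbf{$K$-cocompact}, i.e.\ satisfy $G=\Gamma K$, for a compact set $K$ fixed in advance. The resulting bounds depend on $K$, and non-uniform lattices are not covered. The finiteness theorems of Gelander--Levit \cite{GL} for general locally compact groups also concern cocompact lattices, and take uniform discreteness as a hypothesis.

Our first main result gives both classical theorems, with no restriction of this kind, when the factors are simple Kazhdan groups.

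\begin{thmintro}\label{thm:main}
Let $G_1,\dots,G_n$ be non-discrete, topologically simple tdlc groups with property (T), and let $G=G_1\times\dots\times G_n$.
\begin{enumerate}[label=(\roman*)]
\item There is an identity neighbourhood $V$ in $G$ such that every lattice with dense projections has a conjugate meeting $V$ trivially. In particular the covolumes of these lattices have a positive lower bound.
\item For every $v>0$, the lattices with dense projections and covolume at most $v$ lie in finitely many $\Aut(G)$-orbits, and their covolumes form a finite set.
\end{enumerate}
\end{thmintro}

For algebraic groups over local fields, results of this type are obtained from arithmeticity or from the algebraic structure of the ambient group, see \cite{BP,GL2}. The main interest of Theorem~\ref{thm:main} lies in the non-linear case, of which Kac--Moody groups are the basic example.

Consider an indecomposable generalized Cartan matrix of size $d$ that is $2$-spherical and not of finite type, and a prime power $q>1764^d$. The associated simply connected Kac--Moody group over $\mathbf F_q$ acts on two buildings. Let $G_+$ and $G_-$ be the closures of its images in their automorphism groups. These tdlc groups are non-discrete and topologically simple, they have property (T) by \cite{DJ}, and the image of the Kac--Moody group is a non-uniform lattice with dense projections in $G_+\times G_-$. We refer to \cite{CR} for these facts.

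\begin{corintro}
The group $G_+\times G_-$ has a lattice of minimal covolume among those with dense projections. Up to automorphisms, it has only finitely many lattices with dense projections below any given covolume.
\end{corintro}

\subsection{Discreteness and spectral gap}

Part (i) of Theorem~\ref{thm:main} is deduced from an estimate that holds for all the groups considered in \cite{CLB}. A non-compact locally compact group is \textbf{quasi just-non-compact} if each of its closed normal subgroups is discrete or cocompact. It is \textbf{just-non-compact} if each of them is trivial or cocompact. Non-compact closed automorphism groups of connected locally finite graphs with semiprimitive local action are quasi just-non-compact \cite[\S6.2]{CLB}.

Let $G_1,\dots,G_n$ be non-discrete, compactly generated, quasi just-non-compact tdlc groups. We say that a lattice $\Gamma$ in their product $G$ is \textbf{irreducible} if its projection to every proper subproduct is dense. For $n=2$ this just means that $\Gamma$ has dense projections. We write $\mu$ for the invariant probability measure on $G/\Gamma$, and $\Gamma_x=g\Gamma g^{-1}$ for the stabilizer of the point $x=g\Gamma$.

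For each $i$, fix a compact open subgroup $U_i\leq G_i$ that meets the quasi-center trivially (see \S\ref{sec:tdlc}). Fix also a compact symmetric generating set $S_i=U_iS_iU_i$ containing $U_i$. The \textbf{spectral gap} $\kappa(\Gamma)$ is the largest $\kappa\in[0,1]$ such that
\begin{equation}\label{eq:gap}
\kappa\,\Var(f)\leq\int_{S_i}\|sf-f\|^2\,ds\qquad\text{for all $i$ and all } f\in L^2(G/\Gamma).
\end{equation}
Here $\Var(f)=\|f-\int f\,d\mu\|^2$, and $ds$ is the Haar measure giving mass $1$ to $S_i$. Finally put
\[
U_i^{[t]}=\bigcap_{g\in S_i^t}gU_ig^{-1},\qquad U^{[t]}=U_1^{[t]}\times\dots\times U_n^{[t]}\qquad(t\geq0).
\]
The groups $U^{[t]}$ form a basis of identity neighbourhoods in $G$.

\begin{thmintro}\label{thm:gap}
There is a constant $c$, depending only on the groups $G_i$ and on the choice of $U_i$ and $S_i$, with the following property. Let $\Gamma\leq G$ be an irreducible lattice and let $0<\kappa\leq\kappa(\Gamma)$. Put $t_0=\lceil c/\kappa^2\rceil$. Then for all $t\geq t_0$,
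\[
\mu\big\{x\in G/\Gamma:\ \Gamma_x\cap U^{[t]}\neq\{1\}\big\}\leq\tfrac12\,(1-\kappa/4)^{t-t_0}.
\]
In particular $\covol(\Gamma)\geq\vol(U^{[t_0]})$.
\end{thmintro}

Thus a family of irreducible lattices with a uniform spectral gap is weakly uniformly discrete in the sense of Gelander \cite{Gel}. If $G$ has property (T), this applies to the family of all irreducible lattices. An estimate of the same shape for semisimple groups was proved by Gelander--Levit--Margulis \cite{GLM}.

Two limitations should be pointed out. For groups without property (T), such as groups acting on trees, our bound depends on the spectral gap. Moreover \cite[Question~5.1]{CLB} asks for an identity neighbourhood meeting \emph{every} cocompact lattice with dense projections trivially. We do not settle that question in this form, since our neighbourhoods meet \emph{most} conjugates of each lattice trivially.

\subsection{Local rigidity}

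As in \cite{Wang}, the step from a lower bound to a finiteness statement is made by local rigidity. For cocompact lattices in compactly presented groups, the required result is due to Gelander--Levit \cite{GL}. The next theorem covers non-uniform lattices in Kazhdan groups. It assumes neither that the lattice is finitely presented nor that the ambient group is compactly presented.

\begin{thmintro}\label{thm:rigid}
Let $G_1,\dots,G_n$ be non-discrete, compactly generated, just-non-compact tdlc groups, and let $\Gamma\leq G=G_1\times\dots\times G_n$ be a lattice with dense projections. Suppose that $\Gamma$ is cocompact or that $G$ has property (T). Then every homomorphism $\Gamma\to G$ sufficiently close to the inclusion is the restriction of an automorphism of $G$.
\end{thmintro}

The same argument removes the hypothesis of compact presentability from \cite[Theorem~C]{CLB} when the factors are just-non-compact, see Corollary~\ref{cor:cocompact}.

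\subsection{Lattices of large covolume}

Our last result extends two further theorems on semisimple groups: the Benjamini--Schramm convergence of higher rank lattices \cite{7s} (see \cite{GL2} for local fields), and Gelander's bound on the rank \cite{Gel2}.

\begin{thmintro}\label{thm:large}
Let $G$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}[label=(\roman*)]
\item Let $(\Gamma_k)$ be irreducible lattices in $G$ with $\covol(\Gamma_k)\to\infty$. For every compact set $K\subset G$, the proportion of points of $G/\Gamma_k$ that are fixed by a non-trivial element of $K$ tends to $0$.
\item There is a constant $C$ such that every lattice $\Gamma\leq G$ with dense projections is generated by at most $C\covol(\Gamma)$ elements.
\end{enumerate}
\end{thmintro}

\subsection*{Organization}

Section~\ref{sec:prelim} collects the results that we quote, together with two standard facts on spectral gap.

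Theorem~\ref{thm:gap} is proved in Section~\ref{sec:disc}. The spectral gap is used twice, in two different directions. We look at the elements of $\Gamma_x$ that are very small in all factors but the first. The gap for $G_2$ forces them to resemble a normal subgroup of $G_1$, and the results of \cite{CLB} show that this normal subgroup is discrete. It follows that a certain finite subgroup of $\Gamma_x$ hardly changes when $x$ is moved by $G_1$. The gap for $G_1$ then forces that finite subgroup to be trivial.

Section~\ref{sec:rigid} is devoted to local rigidity, and is independent of Section~\ref{sec:disc}. Theorems~\ref{thm:main} and~\ref{thm:large} are proved in Section~\ref{sec:kazhdan}. The use of invariant random subgroups in that section follows \cite{7s}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Quasi just-non-compact groups}\label{sec:tdlc}

The \textbf{quasi-center} $\QZ(L)$ of a tdlc group $L$ consists of the elements with open centralizer. It contains every discrete normal subgroup.

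\begin{prop}[{\cite[Propositions 2.7 and 2.9]{CLB}}]\label{prop:qjnc}
Let $L$ be a non-discrete, compactly generated, quasi just-non-compact tdlc group. Then $\QZ(L)$ is discrete, and every closed normal subgroup not contained in $\QZ(L)$ is cocompact and non-discrete. If $L$ is just-non-compact, then $\QZ(L)=\{1\}$.
\end{prop}

From now on $G=G_1\times\dots\times G_n$ is a product of $n\geq2$ such groups. This includes the situation of Theorem~\ref{thm:main}, because Kazhdan groups are compactly generated and non-discrete topologically simple tdlc groups are just-non-compact. We may assume that $G$ contains a lattice, so that $G$ and its factors are unimodular.

By the proposition we can choose $U_i$ with $U_i\cap\QZ(G_i)=\{1\}$, as in the introduction. We put $U=U^{[0]}$. The normal core of $U_i$ is not cocompact, so it lies in $\QZ(G_i)$ and is trivial. Hence $G_i$ acts faithfully on its \textbf{Cayley--Abels graph}. This is the connected locally finite graph with vertex set $G_i/U_i$ in which $gU_i$ is adjacent to $gsU_i$ for $s\in S_i\setminus U_i$. The action identifies $G_i$ with a closed subgroup of the automorphism group of the graph; in particular $G_i$ is second countable. The group $U_i^{[t]}$ is the pointwise stabilizer of the ball of radius $t$ about the base vertex. It is normal in $U_i$, and
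\begin{equation}\label{eq:sandwich}
U_i^{[t+1]}\leq s^{-1}U_i^{[t]}s\leq U_i^{[t-1]}\qquad(s\in S_i,\ t\geq1).
\end{equation}

\subsection{Chabauty limits and lattices in products}

For a second countable tdlc group $L$, we denote by $\sub(L)$ the space of closed subgroups with the Chabauty topology. It is compact and metrizable. A sequence $(H_k)$ converges to $H$ if and only if the following holds for each compact open set $C\subset L$: for all large $k$, the group $H_k$ meets $C$ exactly when $H$ does.

\begin{lem}[{\cite[Lemmas 3.2 and 3.3]{CLB}}]\label{lem:coco}
Suppose that $L$ is compactly generated and that $(H_k)$ converges to a cocompact subgroup. Then there is a compact set $K\subset L$ with $L=H_kK$ for all large $k$.
\end{lem}

We shall need the following results of Caprace--Le Boudec. Part (i) is Theorem~B together with Theorem~5.2 of \cite{CLB}, and part (ii) is Theorem~A there. Part (iii) combines Corollary~4.13, Remark~4.14 and Proposition~4.6 of the same paper.

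\begin{thm}[Caprace--Le Boudec]\label{thm:CLB}
Let $G$ be as in \S\ref{sec:tdlc}.
\begin{enumerate}[label=(\roman*)]
\item Let $K\subset G$ be compact. Some identity neighbourhood meets all $K$-cocompact lattices with dense projections trivially. Every Chabauty limit of such lattices is a cocompact lattice with dense projections.
\item Let $\Gamma$ be a lattice with dense projections. If $\Gamma$ is cocompact or $G$ has property (T), then only finitely many discrete subgroups of $G$ contain $\Gamma$.
\item Suppose that the factors are topologically simple with property (T), and let $\Gamma$ be a lattice with dense projections. Then $\{1,\dots,n\}$ has a partition into blocks of size at least $2$ such that for each block $\Pi$, the projection of $\Gamma$ to $\prod_{i\in\Pi}G_i$ is an irreducible lattice.
\end{enumerate}
\end{thm}

An \textbf{invariant random subgroup} of $L$ is a conjugation invariant Borel probability measure on $\sub(L)$. The next two results are used only in Section~\ref{sec:kazhdan}. The second one rests on the intermediate factor theorem of Bader--Shalom \cite{BS}, and is needed only for Theorem~\ref{thm:large}(i).

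\begin{thm}[Glasner--Weiss \cite{GW}]\label{thm:GW}
Let a second countable Kazhdan group act continuously on a compact metrizable space. Then every weak-$*$ limit of ergodic invariant probability measures is ergodic.
\end{thm}

\begin{thm}[Hartman--Tamuz \cite{HT}]\label{thm:HT}
Let $L_1,L_2$ be second countable locally compact groups, and let $\nu$ be an invariant random subgroup of $L_1\times L_2$ that is ergodic under both factors. Then there is a closed normal subgroup $N$ of $L_1\times L_2$ such that $\nu$-almost every subgroup is a co-amenable subgroup of $N$.
\end{thm}

\subsection{Spectral gap}

Recall that a subproduct of $G$ acts ergodically on $G/\Gamma$ if and only if $\Gamma$ projects densely to the complementary subproduct.

\begin{lem}\label{lem:T}
If $G$ has property (T), then there is $\kappa_0>0$ such that $\kappa(\Gamma)\geq\kappa_0$ for every irreducible lattice $\Gamma\leq G$.
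\end{lem}

\begin{proof}
Let $(S_i,\varepsilon)$ be a Kazhdan pair for $G_i$, and write $\mathcal E(f)$ for the right hand side of \eqref{eq:gap}. Let $f$ have mean zero. Write $f=f_0+f_1$, where $f_0$ is the orthogonal projection of $f$ to the $U_i$-invariant vectors. Since $S_i=U_iS_iU_i$, we have $\mathcal E(f)=\mathcal E(f_0)+2\|f_1\|^2$.

The group $G_i$ is ergodic on $G/\Gamma$, so $\|sf_0-f_0\|\geq\varepsilon\|f_0\|$ for some $s\in S_i$. This inequality holds on the whole coset $sU_i$. Hence $\mathcal E(f_0)\geq\varepsilon^2\|f_0\|^2/|S_i/U_i|$, and the lemma follows.
\end{proof}

The spectral gap will mostly be used through the next lemma. It is essential that the estimate does not depend on the target space.

\begin{lem}\label{lem:constant}
Let $0<\kappa\leq\kappa(\Gamma)$, and let $\varphi$ be a Borel map from $G/\Gamma$ to a compact metric space. Suppose that for some $i$,
\[
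\mu\{x:\ \varphi(sx)\neq\varphi(x)\}\leq\delta\qquad\text{for all } s\in S_i.
\]
Then $\varphi$ is constant on a set of measure at least $1-2\delta/\kappa$.
\end{lem}

\begin{proof}
Let $\nu=\varphi_*\mu$, and let $\mathcal P$ be a finite Borel partition of the target. Apply \eqref{eq:gap} to the indicator functions of the sets $\varphi^{-1}(P)$, and sum over $P\in\mathcal P$. This gives
\[
\kappa\Big(1-\sum_{P\in\mathcal P}\nu(P)^2\Big)\leq2\delta .
\]
Hence $\nu(P)\geq1-2\delta/\kappa$ for some $P\in\mathcal P$. Now let the mesh of $\mathcal P$ tend to $0$. By compactness we find a point all of whose neighbourhoods have measure at least $1-2\delta/\kappa$. The point itself then has at least that measure.
\end{proof}

\section{Uniform discreteness from the spectral gap}\label{sec:disc}

\subsection{Approximations of normal subgroups of a factor}

Put $W^{[r]}=U_2^{[r]}\times\dots\times U_n^{[r]}$. For a lattice $\Gamma\leq G$, a point $x\in G/\Gamma$ and $r\geq0$, we set
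\[
\Lambda_r(x)=p_1\big(\Gamma_x\cap(G_1\times W^{[r]})\big).
\]
Since $W^{[r]}$ is compact and open, this is a discrete subgroup of $G_1$ depending continuously on $x$. It decreases as $r$ increases. We have
\begin{align}
&\Lambda_r(gx)=g\Lambda_r(x)g^{-1} &&(g\in G_1),\label{eq:equiv}\\
&\Lambda_{r+1}(x)\leq\Lambda_r(sx)\leq\Lambda_{r-1}(x) &&(s\in S_2,\ r\geq1),\label{eq:squeeze}
\end{align}
where the second line follows from \eqref{eq:sandwich}.

For $R\geq1$, the \textbf{$R$-pattern} of a subgroup $H\leq G_1$ is the set $\pi_R(H)$ of those cosets in $S_1^R/U_1^{[R]}$ that meet $H$. It is a subset of a fixed finite set, and it is monotone in $H$. Every compact open subset of $G_1$ is a union of such cosets once $R$ is large. Therefore, if $H_k\to N$ in $\sub(G_1)$ and $\pi_{R_k}(H'_k)=\pi_{R_k}(H_k)$ with $R_k\to\infty$, then $H_k'\to N$ as well.

We call $H$ \textbf{quiet} if $H\cap U_1\leq U_1^{[1]}$. In other words, the stabilizer in $H$ of the base vertex fixes all of its neighbours.

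\begin{prop}\label{prop:quiet}
There is $R\geq1$ with the following property. Let $\Gamma\leq G$ be an irreducible lattice and let $r\geq R$. If $x\mapsto\pi_R(\Lambda_r(x))$ is constant on a set $E\subset G/\Gamma$ with $\mu(E)>1/2$, then $\Lambda_r(x)$ is quiet for all $x\in E$.
\end{prop}

\begin{proof}
Suppose not. Then there are irreducible lattices $\Gamma_k$, integers $r_k\geq R_k\to\infty$, sets $E_k\subset G/\Gamma_k$ of measure $>1/2$ on which $\pi_{R_k}(\Lambda_{r_k}(\cdot))$ is constant, and points $x_k\in E_k$ such that $H_k=\Lambda_{r_k}(x_k)$ is not quiet. After conjugating $\Gamma_k$, we may assume that it is the stabilizer of $x_k$. After passing to a subsequence, we may assume that $H_k$ converges to some $N\in\sub(G_1)$.

We claim that $N$ is normal in $G_1$. Let $g\in G_1$. As $E_k$ has measure $>1/2$, there is $y_k\in E_k$ with $gy_k\in E_k$. The groups $\Lambda_{r_k}(y_k)$ and $\Lambda_{r_k}(gy_k)$ have the same $R_k$-pattern as $H_k$, so both sequences converge to $N$. By \eqref{eq:equiv} we get $gNg^{-1}=N$, as claimed.

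Each $H_k$ meets the compact open set $U_1\setminus U_1^{[1]}$, hence so does $N$. Since $U_1\cap\QZ(G_1)=\{1\}$, Proposition~\ref{prop:qjnc} shows that $N$ is cocompact and non-discrete.

By Lemma~\ref{lem:coco} there is a compact set $K_1$ with $G_1=H_kK_1$ for all large $k$. It follows that
\[
G_1\times W^{[0]}\subset\Gamma_k\,(K_1\times W^{[0]}).
\]
Irreducibility gives $G=\Gamma_k(G_1\times W^{[0]})$. Hence $\Gamma_k$ is $(K_1\times W^{[0]})$-cocompact. By Theorem~\ref{thm:CLB}(i), there is $t$ such that $\Gamma_k\cap U^{[t]}=\{1\}$ for all large $k$. Once $r_k\geq t$, this implies $H_k\cap U_1^{[t]}=\{1\}$. In the limit $N\cap U_1^{[t]}=\{1\}$, which contradicts the fact that $N$ is non-discrete.
\end{proof}

\subsection{Finite stabilizers}

Fix $R$ as in Proposition~\ref{prop:quiet}, and let $D$ be the cardinality of $S_1^R/U_1^{[R]}$. These numbers do not depend on the lattice. For the rest of this section, $\Gamma$ is an irreducible lattice and $0<\kappa\leq\kappa(\Gamma)$. We first use the gap for $G_2$.

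\begin{lem}\label{lem:step1}
Let $m\geq1$ be an integer such that $\varepsilon=4D/(\kappa m)<1/2$. Then there is $r\leq R+m$ such that $\Lambda_r(x)$ is quiet for all $x$ outside a set of measure at most $\varepsilon$.
\end{lem}

\begin{proof}
For a given $x$, the patterns $\pi_R(\Lambda_r(x))$ form a decreasing sequence of subsets of a set with $D$ elements. So there are at most $2D$ values of $r$ for which
\begin{equation}\label{eq:jump}
\pi_R(\Lambda_{r-1}(x))\neq\pi_R(\Lambda_{r+1}(x)).
\end{equation}
Integrating over $x$, we find $r\in\{R+1,\dots,R+m\}$ for which \eqref{eq:jump} holds on a set of measure at most $2D/m$. For $x$ outside this set, \eqref{eq:squeeze} gives
\[
\pi_R(\Lambda_r(sx))=\pi_R(\Lambda_r(x))\qquad\text{for all } s\in S_2 .
\]
By Lemma~\ref{lem:constant}, the pattern $\pi_R(\Lambda_r(x))$ is constant on a set of measure at least $1-\varepsilon>1/2$. We conclude by Proposition~\ref{prop:quiet}.
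\end{proof}

We next use the gap for $G_1$.

\begin{lem}\label{lem:step2}
Suppose that $\Lambda_r(x)$ is quiet outside a set of measure at most $\varepsilon$, where $4\varepsilon/\kappa<1/2$. Then the finite group
\[
F(x)=\Gamma_x\cap(U_1\times W^{[r]})
\]
is trivial outside a set of measure at most $4\varepsilon/\kappa$.
\end{lem}

\begin{proof}
Let $s\in S_1$, and suppose that $\Lambda_r(x)$ and $\Lambda_r(sx)$ are both quiet. By \eqref{eq:equiv}, the groups $\Lambda_r(x)\cap U_1$ and $\Lambda_r(x)\cap s^{-1}U_1s$ then contain each other. Therefore
\[
F(sx)=s\big(\Gamma_x\cap(s^{-1}U_1s\times W^{[r]})\big)s^{-1}=sF(x)s^{-1}.
\]
Let $\varphi(x)\in\sub(W^{[0]})$ be the projection of $F(x)$ to $G_2\times\dots\times G_n$. Conjugation by $s$ does not affect this projection. Hence $\varphi(sx)=\varphi(x)$ outside a set of measure at most $2\varepsilon$. By Lemma~\ref{lem:constant}, there is a set $E$ with $\mu(E)\geq1-4\varepsilon/\kappa>1/2$ on which $\varphi$ is equal to a fixed finite subgroup $M\leq W^{[0]}$.

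Let $w\in W^{[0]}$. Since $w$ normalizes $U_1\times W^{[r]}$, we have $\varphi(wx)=w\varphi(x)w^{-1}$ for all $x$. Taking $x\in E\cap w^{-1}E$, we get $wMw^{-1}=M$. So for $j\geq2$, the group $p_j(M)$ is a finite normal subgroup of $U_j$. Its centralizer is open, whence $p_j(M)\leq U_j\cap\QZ(G_j)=\{1\}$. Thus $M$ is trivial.

It follows that $F(x)\leq\Gamma_x\cap U_1$ for $x\in E$. The discrete group $\Gamma_x\cap G_1$ is normalized by the dense subgroup $p_1(\Gamma_x)$ of $G_1$. It is therefore normal in $G_1$, and contained in $\QZ(G_1)$. Hence it meets $U_1$ trivially, and $F(x)=\{1\}$ for all $x\in E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Put $c=R+34D$ and $m=\lceil33D/\kappa^2\rceil$, so that $R+m\leq t_0$. With $\varepsilon=4D/(\kappa m)$ we have $\varepsilon\leq4\varepsilon/\kappa\leq16/33$. Let
\[
E_t=\{x:\ \Gamma_x\cap U^{[t]}\neq\{1\}\},\qquad a_t=\mu(E_t).
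\]
For $r\leq t$ we have $U^{[t]}\leq U_1\times W^{[r]}$. Hence Lemmas~\ref{lem:step1} and~\ref{lem:step2} show that $a_t<1/2$ for all $t\geq t_0$.

By \eqref{eq:sandwich} we have $sE_{t+1}\subset E_t$ for $s\in S_1$. Consequently
\[
\mu(E_t\,\triangle\,sE_t)=2\mu(sE_t\setminus E_t)\leq2(a_t-a_{t+1}).
\]
Applying \eqref{eq:gap} to the indicator function of $E_t$ gives $\kappa a_t(1-a_t)\leq2(a_t-a_{t+1})$. For $t\geq t_0$ we deduce that $a_{t+1}\leq(1-\kappa/4)a_t$, which proves the estimate.

Finally, for $x\notin E_{t_0}$ the orbit map at $x$ embeds $U^{[t_0]}$ in $G/\Gamma$. This gives the bound on the covolume.
\end{proof}

\section{Local rigidity}\label{sec:rigid}

\subsection{Deformations of homomorphisms with dense image}

We treat one factor at a time. The idea is that finitely many relations of $\Gamma$ suffice to construct a tdlc group that covers the factor, and that the factor is the quotient of this group by its quasi-center.

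\begin{prop}\label{prop:rigid}
Let $L$ be a compactly generated tdlc group with $\QZ(L)=\{1\}$, and let $O\leq L$ be a compact open subgroup with trivial normal core. Let $\Gamma$ be a group with a finite generating set $A$, and let $\rho\colon\Gamma\to L$ be a homomorphism with dense image such that $\rho^{-1}(O)$ is finitely generated.

Then there are a finite set $\mathcal R$ of relations of $\Gamma$ in the generators $A$, and a neighbourhood $\mathcal N$ of $\rho|_A$ in $L^A$, with the following property. Every map $\sigma\in\mathcal N$ that satisfies the relations $\mathcal R$ is of the form $\alpha\circ\rho|_A$, where $\alpha\in\Aut(L)$ and $\alpha(O)=O$.
\end{prop}

\begin{proof}
Let $S=OSO$ be a compact symmetric generating set of $L$ containing $O$, and let $X$ be the associated Cayley--Abels graph on $L/O$. We view $L$ as a closed subgroup of $\Aut(X)$. Put $\Lambda=\rho^{-1}(O)$, and let $B$ be a finite generating set of $\Lambda$. By density there is a finite set $T\subset\Gamma$, containing $1$, which $\rho$ maps bijectively onto a set of representatives of $S/O$. Then $T\Lambda=\rho^{-1}(S)$. This set is symmetric and invariant under left multiplication by $\Lambda$. It generates $\Gamma$, because $\Gamma$ acts vertex-transitively on the connected graph $X$ with stabilizer $\Lambda$.

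Consequently $\Gamma$ satisfies relations of the following forms:
\begin{itemize}
\item $bt=t'\beta$, for each $b\in B\cup B^{-1}$ and $t\in T$, with $t'\in T$ and $\beta$ a word in $B$;
\item $t^{-1}=t'\beta$, for each $t\in T$, with $t'\in T$ and $\beta$ a word in $B$;
\item $a=\omega$, for each $a\in A$, with $\omega$ a word in $B\cup T$.
\end{itemize}
Write the elements of $B\cup T$ as words in $A$, using the empty word for $1$. Let $\mathcal R$ be the resulting finite set of relations. Let $\mathcal N$ be the open set of maps $\sigma\colon A\to L$ such that, on these words, $\sigma(b)\in O$ for all $b\in B$ and $\sigma(t)\in\rho(t)O$ for all $t\in T$.

Let $\Delta=\langle A\mid\mathcal R\rangle$, and let $\Lambda^*\leq\Delta$ be the subgroup generated by $B$. The relations say that $T\Lambda^*$ is invariant under left multiplication by $\Lambda^*$, is symmetric, and generates $\Delta$. The cosets $t\Lambda^*$ are distinct, since their images in $\Gamma$ are. So we obtain a connected locally finite graph $Y$ on $\Delta/\Lambda^*$, in which the neighbours of $\delta\Lambda^*$ are the vertices $\delta t\Lambda^*$ with $t\in T\setminus\{1\}$. Let $\widehat\Delta$ be the closure of the image of $\Delta$ in $\Aut(Y)$, and let $\widehat O$ be the stabilizer in $\widehat\Delta$ of the base vertex. This is a compact open subgroup.

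Now let $\sigma\in\mathcal N$ satisfy $\mathcal R$, and regard it as a homomorphism $\Delta\to L$. The map
\[
q_\sigma\colon Y\to X,\qquad\delta\Lambda^*\mapsto\sigma(\delta)O
\]
is well defined and equivariant. It sends the neighbours of the base vertex bijectively to the neighbours of the base vertex. Hence it is a covering of graphs, and in particular it is surjective. Every element of $\Delta$ descends along $q_\sigma$ to an element of $L$. Passing to pointwise limits, we see that $\sigma$ induces a continuous homomorphism $\widehat\sigma\colon\widehat\Delta\to L$, with $\widehat\sigma(\widehat O)\leq O$.

By uniqueness of path lifting, an element of $\widehat O$ fixes the $r$-ball about the base vertex of $Y$ pointwise if and only if its image under $\widehat\sigma$ fixes the corresponding ball of $X$ pointwise. Writing $\widehat O^{[r]}$ and $O^{[r]}$ for the pointwise stabilizers of these balls, we obtain injective homomorphisms of finite groups
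\begin{equation}\label{eq:balls}
\widehat O/\widehat O^{[r]}\longrightarrow O/O^{[r]}\qquad(r\geq0).
\end{equation}
In particular $\widehat\sigma$ is injective on $\widehat O$, so its kernel is discrete.

All of this applies to $\sigma=\rho$. In that case the maps \eqref{eq:balls} are surjective, since $\rho(\Lambda)$ is dense in $O$. So the two sides of \eqref{eq:balls} have the same order. As neither side depends on $\sigma$, the maps \eqref{eq:balls} are bijective for every $\sigma$. By compactness $\widehat\sigma(\widehat O)=O$. The image of $\widehat\sigma$ is also vertex-transitive on $X$. Hence $\widehat\sigma$ is open and surjective.

The kernel of $\widehat\sigma$ is discrete and normal, so it is contained in $\QZ(\widehat\Delta)$. Conversely the open homomorphism $\widehat\sigma$ maps $\QZ(\widehat\Delta)$ into $\QZ(L)=\{1\}$. Therefore
\[
\ker\widehat\sigma=\QZ(\widehat\Delta)=\ker\widehat\rho .
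\]
It follows that $\widehat\sigma=\alpha\circ\widehat\rho$ for a topological automorphism $\alpha$ of $L$, and $\alpha(O)=O$.
\end{proof}

\subsection{Deformations of lattices in products}

Let $\mathcal A$ be the group of those $\alpha\in\Aut(G_1)\times\dots\times\Aut(G_n)$ that map $U$ to a conjugate of $U$. It contains the inner automorphisms and preserves the Haar measure. Hence the covolume is constant on $\mathcal A$-orbits of lattices.

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
The group $\Gamma\cap p_i^{-1}(U_i)$ is a lattice in the compactly generated open subgroup $p_i^{-1}(U_i)$. Either this lattice is cocompact, or $p_i^{-1}(U_i)$ has property (T). In both cases it is finitely generated \cite{BHV}, and so is $\Gamma$ for the same reason. By Proposition~\ref{prop:qjnc} we have $\QZ(G_i)=\{1\}$. So Proposition~\ref{prop:rigid} applies to each projection $p_i\colon\Gamma\to G_i$, with $O=U_i$. It shows that every homomorphism close to the inclusion is the restriction of an element of $\mathcal A$.
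\end{proof}

Only finitely many relations enter Proposition~\ref{prop:rigid}. This lets us pass from deformations to Chabauty limits, even if $\Gamma$ is not finitely presented.

\begin{prop}\label{prop:chabauty}
Let $G$ and $\Gamma$ be as in Theorem~\ref{thm:rigid}. Let $(\Gamma_k)$ be a sequence of subgroups converging to $\Gamma$, all of which meet a fixed identity neighbourhood $V$ trivially. Then the groups $\Gamma_k$ lie in finitely many $\mathcal A$-orbits.
\end{prop}

\begin{proof}
Let $A$ be a finite generating set of $\Gamma$. Let $\mathcal R$ be the union of the sets of relations given by Proposition~\ref{prop:rigid} for the $n$ projections. For each $a\in A$, choose $\sigma_k(a)\in\Gamma_k$ converging to $a$.

If $w$ is a relator in $\mathcal R$, then $\sigma_k(w)$ belongs to $\Gamma_k$ and tends to $1$. As $\Gamma_k\cap V=\{1\}$, it equals $1$ for large $k$. So for large $k$, Proposition~\ref{prop:rigid} provides $\alpha_k\in\mathcal A$ with $\alpha_k(a)=\sigma_k(a)$ for all $a\in A$. Then $\alpha_k^{-1}(\Gamma_k)$ is a discrete subgroup containing $\Gamma$. By Theorem~\ref{thm:CLB}(ii) there are only finitely many such subgroups.
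\end{proof}

\begin{cor}\label{cor:cocompact}
Suppose that the factors of $G$ are just-non-compact, and let $K\subset G$ be compact. Then the $K$-cocompact lattices with dense projections lie in finitely many $\mathcal A$-orbits.
\end{cor}

\begin{proof}
Otherwise there is a convergent sequence of such lattices in pairwise distinct orbits. By Theorem~\ref{thm:CLB}(i), it satisfies the hypotheses of Proposition~\ref{prop:chabauty}, a contradiction.
\end{proof}

\section{Covolume bounds in Kazhdan groups}\label{sec:kazhdan}

In this section the factors of $G$ are topologically simple and have property (T).

\subsection{The Kazhdan--Margulis theorem}

The following statement implies Theorem~\ref{thm:main}(i).

\begin{thm}\label{thm:wud}
For every $\varepsilon>0$ there is $t$ such that every lattice $\Gamma\leq G$ with dense projections satisfies
\[
\mu\{x\in G/\Gamma:\ \Gamma_x\cap U^{[t]}\neq\{1\}\}\leq\varepsilon .
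\]
\end{thm}

\begin{proof}
Apply Theorem~\ref{thm:gap} and Lemma~\ref{lem:T} to each subproduct of $G$ with at least two factors. We obtain $t$ such that the analogous estimate holds, with $\varepsilon/n$ in place of $\varepsilon$, for all irreducible lattices in all these subproducts.

Now let $\Gamma$ have dense projections, and take the partition given by Theorem~\ref{thm:CLB}(iii). For a block $\Pi$, let $G_\Pi$ be the corresponding subproduct and $\Gamma_\Pi$ the projection of $\Gamma$ to it. The natural map $G/\Gamma\to G_\Pi/\Gamma_\Pi$ preserves the invariant probability measures. A non-trivial element of $\Gamma_x\cap U^{[t]}$ has a non-trivial projection to some $G_\Pi$. Summing over the blocks gives the result.
\end{proof}

\subsection{The Wang finiteness theorem}

Let $V=U^{[t]}$ be given by Theorem~\ref{thm:wud} for $\varepsilon=1/2$. Let $(\Gamma_k)$ be a sequence of lattices with dense projections. Denote by $\nu_k$ the invariant random subgroup obtained by taking the stabilizer of a random point of $G/\Gamma_k$, and suppose that $\nu_k$ converges weak-$*$ to $\nu$. Let $\mathcal O_k$ be the set of conjugates of $\Gamma_k$ that meet $V$ trivially, and put
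\[
\mathcal K=\bigcap_{m}\overline{\bigcup_{k\geq m}\mathcal O_k}\ \subset\ \sub(G).
\]
Every member of $\mathcal K$ meets $V$ trivially, and is thus discrete.

\begin{prop}\label{prop:limit}
We have $\nu(\mathcal K)\geq1/2$. If $\nu$-almost every member of $\mathcal K$ is a lattice, then some $\mathcal A$-orbit contains $\Gamma_k$ for infinitely many $k$.
\end{prop}

\begin{proof}
We have $\nu_k(\mathcal O_k)\geq1/2$ for all $k$. So each of the closed sets in the decreasing intersection defining $\mathcal K$ has $\nu$-measure at least $1/2$. This proves the first assertion.

Fix $i$. The Kazhdan group $\prod_{j\neq i}G_j$ acts ergodically on each $G/\Gamma_k$. By Theorem~\ref{thm:GW}, it acts ergodically on $(\sub(G),\nu)$. The Borel map $H\mapsto\overline{p_i(H)}$ is invariant under that group, so it is $\nu$-almost everywhere equal to a fixed subgroup $N_i\leq G_i$. Since $\nu$ is $G_i$-invariant, $N_i$ is normal. A lattice of $G$ has a non-trivial projection to the non-compact group $G_i$. So our hypothesis gives $N_i\neq\{1\}$, and hence $N_i=G_i$.

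It follows that $\mathcal K$ contains a lattice $\Gamma$ with dense projections. Along a subsequence, $\Gamma$ is a limit of conjugates of $\Gamma_k$ that meet $V$ trivially. We conclude by Proposition~\ref{prop:chabauty}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
It suffices to show that the lattices in question lie in finitely many $\mathcal A$-orbits. Suppose that $(\Gamma_k)$ is a sequence of lattices with dense projections and covolume at most $v$, in pairwise distinct orbits. We may assume that $(\nu_k)$ converges. By Proposition~\ref{prop:limit}, we reach a contradiction once we show that every $H\in\mathcal K$ is a lattice.

This is Chabauty's classical argument. Write $H$ as a limit of lattices $H_k$ of covolume at most $v$ with $H_k\cap V=\{1\}$. Let $C\subset G$ be a compact set that injects into $G/H$. The compact set $C^{-1}C\setminus V$ is disjoint from $H$, hence from $H_k$ for large $k$. Then $C^{-1}C\cap H_k\subset\{1\}$, so $C$ injects into $G/H_k$, and $\vol(C)\leq v$. By inner regularity, a Borel fundamental domain for the discrete group $H$ has volume at most $v$. As $G$ is unimodular, $H$ is a lattice.
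\end{proof}

\subsection{Lattices of large covolume}

\begin{proof}[Proof of Theorem~\ref{thm:large}(i)]
We first show that $\nu_k$ converges to the Dirac mass at the trivial subgroup. We may assume that it converges to some $\nu$. Since the lattices are irreducible, Theorem~\ref{thm:GW} shows that $\nu$ is ergodic under every factor $G_i$. Let $N$ be the closed normal subgroup given by Theorem~\ref{thm:HT}. As the factors are topologically simple and non-abelian, $N$ is a subproduct of $G$.

Suppose that $N=G$. A co-amenable closed subgroup of a Kazhdan group has finite covolume, because its quasi-regular representation has a non-zero invariant vector. So almost every member of $\mathcal K$ is a lattice. By Proposition~\ref{prop:limit}, the covolume of $\Gamma_k$ is constant along a subsequence, contrary to the hypothesis.

Hence some factor $G_i$ centralizes $N$. That factor acts both trivially and ergodically on $(\sub(G),\nu)$, so $\nu$ is the Dirac mass at a normal subgroup. This subgroup belongs to $\mathcal K$. It is therefore discrete, and thus trivial.

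Now let $K\subset G$ be compact and let $\varepsilon>0$. Take $t$ as in Theorem~\ref{thm:wud}. The subgroups that avoid $K\setminus U^{[t]}$ form an open neighbourhood of the trivial subgroup, whose $\nu_k$-measure tends to $1$. The subgroups that meet $U^{[t]}$ non-trivially have $\nu_k$-measure at most $\varepsilon$. Since $\varepsilon$ is arbitrary, the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}(ii)]
Let $S=S_1\times\dots\times S_n$, and let $X$ be the associated Cayley--Abels graph on $G/U$. Fix $\varepsilon>0$, to be chosen in terms of $G$ only, and take $t$ as in Theorem~\ref{thm:wud}. Call the vertex $gU$ \emph{thick} if $\Gamma\cap gU^{[t]}g^{-1}=\{1\}$. The stabilizer in $\Gamma$ of a thick vertex has order at most $m=|U:U^{[t]}|$. So each $\Gamma$-orbit of thick vertices contributes at least $\vol(U^{[t]})$ to the covolume, and the number of these orbits is at most $\covol(\Gamma)/\vol(U^{[t]})$.

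Let $\mathcal C$ be the set of connected components of the subgraph of $X$ spanned by the thick vertices. We claim that $\Gamma$ fixes one of them. Consider the unitary representation of $G$ induced from $\ell^2(\mathcal C)$. It is the action by right translation on the $\Gamma$-equivariant maps $G\to\ell^2(\mathcal C)$ that are square-integrable for the probability measure on $\Gamma\backslash G$. Put $\xi(g)=\delta_Z$ if $gU$ lies in the component $Z\in\mathcal C$, and $\xi(g)=0$ if $gU$ is not thick. Then
\[
\|s\xi-\xi\|^2\leq2\varepsilon\qquad\text{for all } s\in S.
\]
By property (T), the distance from $\xi$ to the invariant vectors is $O(\sqrt\varepsilon)$, where the implied constant depends only on $G$ and $S$. An invariant vector is a constant map whose value $\eta\in\ell^2(\mathcal C)$ is fixed by $\Gamma$. So if $\varepsilon$ is small enough, there are such an $\eta$ and a component $Z$ with $\|\delta_Z-\eta\|<1/2$. Then $\|\delta_{\gamma Z}-\delta_Z\|<1$ for all $\gamma\in\Gamma$, which proves the claim.

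Thus $\Gamma$ acts on the connected graph $Z$, with vertex stabilizers of order at most $m$. Choose a connected set of representatives for the vertex orbits. Then $\Gamma$ is generated by the stabilizers of these vertices, together with one element for each edge of $Z$ leaving that set. Writing $d$ for the degree of $X$, we get at most $(m+d)\covol(\Gamma)/\vol(U^{[t]})$ generators.
\end{proof}

\end{document}
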